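\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Pmk}{\mathcal{P}^-_{k}}
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\CR}{\mathcal{C}_R}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{{\rm Tr}}
\newcommand{\diam}{{\rm diam}\,}

\title{Degenerate Lane-Emden equations near the critical exponent\\ and a Huisken theorem for the Ambrosio-Soner flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $U_p$ be the positive solution of the Dirichlet problem for $\Pmk(D^2u)+u^p=0$ in a uniformly convex domain of $\RN$, where $\Pmk$ is the sum of the $k<N$ smallest eigenvalues. As $p$ increases to the critical exponent $1$, we show that $U_p^{1-p}/(1-p)$ converges to the arrival time of the motion by the sum of the $k$ largest principal curvatures. Our main result is a counterpart of Huisken's theorem for this degenerate flow: every uniformly convex body shrinks to a point and becomes round in $k+1$ directions, along a set of scales of density one. For $k=N-1$ we obtain the exact asymptotics of $U_p$, and a Gaussian profile, in every smooth uniformly convex domain. For $k\le N-2$ a single domain can have an infinite dimensional family of limit profiles.
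\end{abstract}

\section{Introduction and main results}

Let $1\le k<N$ and let $\Pmk(X)=\lambda_1(X)+\dots+\lambda_k(X)$, where $\lambda_1(X)\le\dots\le\lambda_N(X)$ are the eigenvalues of the symmetric matrix $X$. This paper concerns the viscosity solutions of
\begin{equation}\label{DP}
u>0,\quad \Pmk(D^2u)+u^p=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
We assume that $\Omega\in\CR$, which means that the domain $\Omega$ is an intersection of balls of radius $R$.

Galise \cite{G} proved that the critical exponent of \eqref{DP} is $p=1$: there is no solution for $p\ge1$, and there is exactly one, $U_p$, for $0<p<1$. He also began the asymptotic analysis as $p\to1$. He showed that $M_p=\max U_p\to0$ and considered
\begin{equation}\label{resc}
\tilde U_p(y)=\frac1{M_p}U_p\Big(M_p^{\frac{1-p}2}y\Big).
\end{equation}
In a ball centered at the origin, where $U_p$ is explicit, the limit is $\exp(-|y|^2/2k)$. The same holds for domains which depend on $p$ and approach balls fast enough \cite[Proposition 3.5]{G}. The behaviour in a fixed domain other than a ball was left open.

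We shall see that this is a question about the singularities of a geometric flow. For $\xi\ne0$ let $\mathcal G(\xi,X)$ be the sum of the $k$ smallest eigenvalues of the quadratic form $X$ restricted to $\xi^\perp$. Set
$$
\eps=1-p,\qquad T_p=\frac{U_p^{\,\eps}}{\eps}.
$$

\begin{theorem}\label{thm1}
Let $\Omega\in\CR$. As $p\to1$, $T_p$ converges uniformly in $\overline\Omega$ to a viscosity solution $T$ of
\begin{equation}\label{AS}
\mathcal G(DT,D^2T)+1=0\quad\text{in }\Omega,\qquad T=0\quad\text{on }\partial\Omega .
\end{equation}
In particular $M_p^{1-p}/(1-p)\to T_*:=\max T$.
\end{theorem}

Equation \eqref{AS} says that the boundaries of the sets $\Omega_t=\{T>t\}$ move with speed equal to the sum of their $k$ largest principal curvatures. Equivalently, $(T-t)^+$ solves $v_t=\mathcal G(Dv,D^2v)$, so that $\RN\setminus\Omega_t$ is the $k$-dimensional level set flow of $\RN\setminus\Omega$ in the sense of Ambrosio and Soner \cite{AS}. The same motion has recently appeared in the study of the online Koml\'os game \cite{GK}. For the opposite motion, by the smallest curvature, see \cite{LR}.

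If $k=N-1$ this is the mean curvature flow, and $\Omega_t$ shrinks to a round point by the theorems of Huisken \cite{H} and Gage-Hamilton \cite{GH}. Andrews \cite{A1} extended this conclusion to smooth convex speeds of degree one which are strictly increasing in each curvature; see also \cite{AMZ}. For $k\le N-2$ our speed is neither smooth nor strictly increasing, and the conclusion is false. The main result of the paper says what replaces it. Put $r(t)=\sqrt{2k(T_*-t)}$.

\begin{theorem}\label{thm2}
Let $\Omega\in\CR$ and $1\le k<N$.
\begin{itemize}
\item[(1)] The sets $\Omega_t$ are convex and shrink to a point. Taking this point as the origin, one has $B_{c\,r(t)}\subset\Omega_t\subset B_{C\,r(t)}$ for some constants $c,C>0$.
\item[(2)] Given $\eta\in(0,1)$, let $G_\eta$ be the set of $\tau$ such that, at the time $t=T_*-e^{-\tau}$, there is a subspace $E$ of dimension $k+1$ with
\begin{equation}\label{round}
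E\cap B_{(1-\eta)r(t)}\ \subset\ \Omega_t\ \subset\ \big(E\cap B_{(1+\eta)r(t)}\big)\times E^\perp .
\end{equation}
Then $|G_\eta\cap[0,L]|/L\to1$ as $L\to\infty$. If $k\ge N-2$, then $G_\eta$ contains a half-line.
\end{itemize}
\end{theorem}

\noindent
Thus, with no symmetry or closeness assumption, $\Omega_t$ fits into a round cylinder and fills a cross-section of it. By Theorem \ref{thm1} this describes the superlevel sets of $U_p$ for $p$ close to $1$.

When $k=N-1$ we can follow $U_p$ down to the scale in \eqref{resc}. Let $H$ be the mean curvature of $\Gamma_t=\partial\Omega_t$, and let $S$ be the solution along the flow of
\begin{equation}\label{S}
\partial_tS=\Delta_{\Gamma_t}S+2\langle\nabla\log H,\nabla S\rangle+t\,|\nabla\log H|^2,\qquad S=0\ \text{ on }\Gamma_0 .
\end{equation}
We regard $S$ as a function on $\overline\Omega\setminus\{0\}$.

\begin{theorem}\label{thm3}
Let $k=N-1$, let $\Omega\in\CR$ be smooth, and take the extinction point as the origin. Then $S$ extends continuously to $\overline\Omega$ and
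$$
U_p=\big((1-p)T\big)^{\frac1{1-p}}\exp\Big(-\frac ST+o(1)\Big)\qquad\text{locally uniformly in $\Omega$, as }p\to1 .
$$
Moreover $\tilde U_p(y)\to\exp(-|y|^2/2k)$ locally uniformly in $\RN$, and $M_p\sim e^{-\Lambda}((1-p)T_*)^{\frac1{1-p}}$ with $\Lambda=S(0)/T_*$. If $N=2$, then
$$
T_*=\frac{|\Omega|}{2\pi},\qquad \Lambda=\frac1{|\Omega|}\int_0^{T_*}t\int_{\Gamma_t}\frac{|\nabla H|^2}{H}\,ds\,dt .
$$
\end{theorem}

The last result shows that the number $k+1$ in Theorem \ref{thm2} is sharp, and that the Gaussian limit is universal only for $k=N-1$. For $k\le N-2$ write $x=(x',x'')\in\R^{k+1}\times\R^{N-k-1}$. Given $0<a<1/k$, let $\mathcal H_a$ be the set of $C^{1,1}$ functions $h(x'')$ with $h(0)=0$, $Dh(0)=0$ and $aI\le D^2h\le I/k$.

\begin{theorem}\label{thm4}
Let $k\le N-2$ and $0<a<1/k$. There is a domain $\Omega$, in $\CR$ for some $R$, with $B_{\sqrt{2k}}\subset\Omega\subset B_{\sqrt{2/a}}$, for which the locally uniform limit points of $\tilde U_p$ as $p\to1$ are exactly the functions
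$$
\exp\Big(-\frac{|y'|^2}{2k}-h(y'')\Big),\qquad h\in\mathcal H_a .
$$
\end{theorem}

\noindent
These domains are as close to a ball as we wish, and their flows have no limit shape.

\medskip
Let us describe the proof of Theorem \ref{thm2}. We approximate the speed by smooth convex ones. The rate at which these flows become round degenerates, but the pinching estimate and the Harnack inequality of Andrews \cite{A1,A2} are uniform. We examine the points where the pinching is worst, during an interval in which it hardly improves. There are two new steps. First, at such points the $k$ largest curvatures must coincide. Otherwise a propagation argument modelled on Bony's \cite{B} produces a circle on the boundary, and the body is too thin in the directions of this circle. Second, if some other curvature is smaller, we can project the body along the corresponding direction almost without changing the extinction time. We conclude by induction on the dimension.

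Two questions remain open. For $k\le N-3$ we do not know whether the exceptional scales in Theorem \ref{thm2} can occur. For $k\le N-2$ we let $p\to1$ first and $t\to T_*$ afterwards, and we do not prove that the limits of \eqref{resc} are always Gaussian on a subspace of dimension $k+1$.

\medskip
Section \ref{sec2} introduces the smooth flows and contains the proof of Theorem \ref{thm1}. Theorems \ref{thm2}, \ref{thm3} and \ref{thm4} are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5} respectively.

\section{Preliminaries}\label{sec2}

We use two facts from \cite[Lemma 2.4 and proof of Proposition 3.3]{G}. If $\varphi\in C^2$ and $T_p-\varphi$ has a local maximum (resp. minimum) at a point of $\Omega$, then at that point
\begin{equation}\label{visc}
\Pmk\Big(D^2\varphi+\frac p{\eps T_p}D\varphi\otimes D\varphi\Big)+1\ge0\qquad(\text{resp. }\le0).
\end{equation}
Moreover $T_p\le(R^2-|x-y|^2)/2k$ for each of the balls $B_R(y)$ defining $\Omega$, so that
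\begin{equation}\label{bdry}
0<T_p\le \frac Rk\,{\rm dist}(\cdot,\partial\Omega)\quad\text{in }\Omega .
\end{equation}
Since $\Pmk(X)$ is the least trace of $X$ on a $k$-dimensional subspace,
\begin{equation}\label{alg}
\Pmk(X)\le\Pmk(X+\lambda\,\xi\otimes\xi)\le\mathcal G(\xi,X)\qquad(\lambda\ge0,\ \xi\ne0).
\end{equation}
As $\lambda\to\infty$ the middle term increases to $\mathcal G(\xi,X)$, locally uniformly in $\xi\neq0$ and $X$.

\medskip
For an even integer $m$ and $\kappa\in\R^{N-1}$ let
$$
F(\kappa)=\Big(\sum_{|I|=k}\Big(\sum_{i\in I}\kappa_i\Big)^m\Big)^{1/m},\qquad \delta_m=2^{N/m}-1 .
$$
For $k\le n\le N-1$ we define $F$ on $\R^n$ by setting the missing variables equal to zero. We also regard $F$ as a function of symmetric matrices. It is convex, homogeneous of degree one, and smooth and strictly increasing on the positive cone. Write $\dot F^i=\partial F/\partial\kappa_i$. If $0<\kappa_1\le\dots\le\kappa_n$ and $F_0=\kappa_{n-k+1}+\dots+\kappa_n$, then
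\begin{equation}\label{F1}
F_0\le F\le(1+\delta_m)F_0,\qquad \dot F^i\le2^N,\qquad \dot F^i\ge2^{-N}\ \text{ for }i>n-k,
\end{equation}
\begin{equation}\label{F2}
\dot F^i\,(\kappa_{n-k+1}-\kappa_i)\le\delta_mF\qquad\text{for }i\le n-k .
\end{equation}
The first line follows from the definition. The second follows from convexity, because raising $\kappa_i$ to $\kappa_{n-k+1}$ does not change $F_0$.

By a \emph{smooth solution} we mean a family of smooth convex bodies $K_t\subset\R^{n+1}$, $t_0\le t<t_*$, with positive principal curvatures, whose boundaries move with velocity $-F\nu$. Here $\nu$ is the outer normal and $t_*$ is the maximal time. We denote by $A$ the Weingarten map and by $s(\xi,t)$ the support function, which is homogeneous of degree one in $\xi$. The following facts are known.
\begin{itemize}
\item Every smooth body with positive curvatures generates a smooth solution. It shrinks to a point and converges to a ball after rescaling (\cite{A1} for $n\ge2$, \cite{GH} for $n=1$).
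\item If $n\ge2$ and $\kappa_1\ge c_0\kappa_n$ on the boundary of a convex body, then the ratio of its circumradius to its inradius is at most $C(n,c_0)$ \cite[Section 5]{A1}.
\item Smooth solutions satisfy the Harnack inequality \cite{A2}
\begin{equation}\label{har}
\partial_tF-A^{-1}(\nabla F,\nabla F)+\frac F{2(t-t_0)}\ge0 .
\end{equation}
\end{itemize}
Inequality \eqref{har} says that $\sqrt{t-t_0}\,F$ is nondecreasing when the normal is kept fixed. Integrating $\partial_ts=-F$ from $t$ to $t_*$ we get
\begin{equation}\label{speed}
F\le\sqrt{\frac{t_*-t_0}{t-t_0}}\ \frac{\diam K_t}{t_*-t}.
\end{equation}

We can write $\Omega=\{\phi<0\}$ with $\phi=\sup_y(|x-y|^2-R^2)$. Mollifying $\phi$ gives smooth convex domains $\Omega^m\subset\Omega$ which converge to $\Omega$ and have curvatures at least $1/(2R)$. Let $K^m_t$ be the smooth solution with exponent $m$ starting from $\overline{\Omega^m}$ at $t=0$. Let $T^m$ be its arrival time, extended by zero to $\overline\Omega$. In $\overline{\Omega^m}$, except at the extinction point $x_m$, it is smooth and
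$$
\mathcal G(DT^m,D^2T^m)=-F_0/F\in\big[-1,-(1+\delta_m)^{-1}\big].
$$

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{visc} and \eqref{alg}, $T_p-(1+2\delta_m)T^m$ has no local maximum in $\Omega^m\setminus\{x_m\}$. It has none at $x_m$ either. Indeed
$$
T^m(x)=T^m(x_m)-\frac{|x-x_m|^2}{2F(1,\dots,1)}+o(|x-x_m|^2),
$$
so we could use $\varphi=-(1+\frac32\delta_m)|x-x_m|^2/(2F(1,\dots,1))$ in \eqref{visc}, contradicting \eqref{F1}. In view of \eqref{bdry}, it follows that $T_p\le T^m+\omega_m$ in $\overline\Omega$, where $\omega_m\to0$ is independent of $p$.

For the opposite inequality fix $m$. Let $\Phi$ be smooth and constant near $\max T^m$, with $\Phi(0)=0$ and $0\le\Phi'<1$. Put $\varphi=\Phi(T^m)$. Suppose that $T_p-\varphi$ has a negative minimum on $\overline{\Omega^m}$ along a sequence $p\to1$. The minimum points are interior, and we may assume that they converge to some $x$. If $\Phi'(T^m(x))>0$, then \eqref{visc} gives $\mathcal G(D\varphi,D^2\varphi)\le-1$ at $x$, which is false. Otherwise $\Phi''(T^m(x))=0$ too, so $D^2\varphi(x)=0$, and \eqref{visc} contradicts the first inequality in \eqref{alg}. Since $\Phi$ can be uniformly close to the identity, $\liminf_{p\to1}\min(T_p-T^m)\ge0$.

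Hence $T_p$ and $T^m$ converge uniformly to the same function $T$. Passing to the limit in \eqref{visc} gives \eqref{AS}. At critical points of the test function one uses \eqref{alg} and the fact that the lower semicontinuous envelope of $\mathcal G$ at $(0,X)$ is $\Pmk(X)$.
\end{proof}

\section{The shape of $\Omega_t$ near the extinction time}\label{sec3}

Consider a smooth solution in $\R^{n+1}$, with $n\ge2$ and $k\le n\le N-1$. Let $X$ be the position vector and $e_1,\dots,e_n$ an orthonormal principal frame. Put $\mathcal L=\dot F^{ij}\nabla_i\nabla_j$, $\alpha=\sum\dot F^l\kappa_l^2$ and $|\nabla\phi|_F^2=\sum\dot F^l|\nabla_l\phi|^2$. The evolution equations \cite[Section 3]{A1} are
$$
(\partial_t-\mathcal L)X=0,\quad(\partial_t-\mathcal L)\nu=\alpha\nu,\quad(\partial_t-\mathcal L)F=\alpha F,\quad(\partial_t-\mathcal L)A=\alpha A+F\mathcal N,
$$
where $\mathcal N_{ij}=F^{-1}\ddot F(\nabla_iA,\nabla_jA)$ is nonnegative definite by convexity. We work with the operator
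$$
\D=\partial_t-\mathcal L-2\dot F^{ij}\nabla_i\log F\,\nabla_j,\qquad\text{for which}\qquad\D(\phi/F)=F^{-1}(\partial_t-\mathcal L-\alpha)\phi .
$$
Let $B=A/F$, with eigenvalues $0<\beta_1\le\dots\le\beta_n\le1$, and set
$$
q=\tr B-\tfrac14\tr B^2,\qquad \Q=\tr\,\mathcal N+|\nabla B|_F^2,\qquad g=|\nabla\log F|_F .
$$
Then
\begin{equation}\label{Dq}
\D B=\mathcal N\ge0,\qquad \D q\ge\tfrac12\Q,\qquad \D\log F=\alpha-g^2 .
\end{equation}
By the maximum principle $\min\kappa_1$, $\min\beta_1$ and $\mu(t):=\min_{\partial K_t}q\in[0,n]$ are nondecreasing. We also have
\begin{equation}\label{cod}
g^2\le C(N)\,\beta_1^{-2}\Q\qquad\text{if }k\ge2 .
\end{equation}
Indeed, given $l$, choose $i>n-k$ with $i\ne l$. The Codazzi equations give $\beta_i\nabla_l\log F=\nabla_iB_{li}-\nabla_lB_{ii}$, and \eqref{cod} follows from \eqref{F1}.

Let $\hat B$ be the $(n+1)\times(n+1)$ matrix which acts as $B$ on $\nu^\perp$ and annihilates $\nu$. Its derivatives, taken entry by entry, are
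\begin{align}
\nabla_l\hat B&=\nabla_lB-F\beta_l^2\,(e_l\otimes\nu+\nu\otimes e_l),\label{B1}\\
\D\hat B&=\mathcal N+2\sum_l\dot F^l\kappa_l\big[\kappa_l\beta_l(e_l\otimes e_l-\nu\otimes\nu)+w_l\otimes\nu+\nu\otimes w_l\big],\label{B2}
\end{align}
where $w_l=(\nabla_lB)e_l+\beta_l(\nabla_l\log F)e_l$. To check this, extend the frame so that it is parallel at the given point and $\partial_te_i=-(\nabla_iF)\nu$. Then $\nabla_le_i=-A_{li}\nu$ and $(\partial_t-\mathcal L)e_i=\dot F^i\kappa_i^2e_i$ at that point, and the product rule applies.

Fix $c_0>0$. We call the solution \emph{pinched} if $\beta_1\ge c_0$. Constants may depend on $N$ and $c_0$, but never on $m$. We call the solution \emph{normalized} if it is defined on $[-4,0)$ and shrinks to the origin at time $0$.

\begin{lemma}\label{bounds}
A normalized pinched solution satisfies, for $-1\le t<0$,
$$
c\le\sqrt{-t}\,\kappa_i\le C,\qquad c\sqrt{-t}\le s(\nu,t)\le C\sqrt{-t}.
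$$
\end{lemma}
\begin{proof}
The inradius and the circumradius are comparable, so comparison with spheres shows that $\diam K_t$ is comparable to $\sqrt{-t}$. By \eqref{speed}, $F\le C/\sqrt{-t}$. At time $2t$ there is a point where $F\ge c/\sqrt{-t}$. Join it to any point at time $t$ by a path $\gamma$ of speed at most $C/\sqrt{-t}$. Since $A\le FI$, \eqref{har} gives $\frac d{dt}\log F\ge-\frac14|\dot\gamma|^2-\frac14$ along $\gamma$. Thus $F\ge c/\sqrt{-t}$ everywhere. The bounds on $s$ follow by integrating $\partial_ts=-F$.
\end{proof}

Let the solution be normalized and pinched, let $n>k$, and let $\pi$ be the orthogonal projection along a unit vector $e$. The \emph{shadow flow} $\tilde K_t$, $-1\le t<\tilde t_*$, is the smooth solution in $e^\perp$ starting from $\pi K_{-1}$. We denote its support function by $\tilde s$.

At a normal $\nu\perp e$, the Weingarten map of $\pi K_t$ is the inverse of the restriction of the form $A^{-1}$ to $\{\nu,e\}^\perp$. Its eigenvalues lie in $[\kappa_1,\kappa_n]$, and its extension by zero is at most $A$. So the shadow flow is pinched with the same $c_0$. Moreover $\pi K_t$ shrinks at least as fast as the flow prescribes, so that
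\begin{equation}\label{incl}
\pi K_t\subset\tilde K_t,\qquad \tilde t_*\ge0 .
\end{equation}

\begin{lemma}\label{supp}
Let $W=s(\nu,t)+s(-\nu,t)$ be the width. Then
$$
\D(W/F)\le-4,\qquad \D\Big(\frac{\tilde s(\pi\nu,t)-s(\nu,t)}F\Big)\le\frac{2\sum_l\dot F^l\langle e_l,e\rangle^2}{1-\langle\nu,e\rangle^2}\quad\text{where }\nu\ne\pm e .
$$
\end{lemma}
\begin{proof}
If $\sigma(\xi,t)$ is homogeneous of degree one in $\xi$, the equation for $\nu$ gives
$$
\D\big(\sigma(\nu,t)/F\big)=F^{-1}\big[\partial_t\sigma-\tr(\dot FA\,D^2\sigma\,A)\big].
$$
For $\sigma=s$ we have $D^2\sigma=A^{-1}$ on $\nu^\perp$, and the result is $-2$.

For $\sigma=s(-\xi,t)$ let $P=I$, $\lambda=1$, and let $A'$ be the Weingarten map at the normal $-\nu$. For $\sigma=\tilde s(\pi\xi,t)$ let $P$ be the projection onto $\{\nu,e\}^\perp$, $\lambda=|\pi\nu|$, and let $A'$ be the Weingarten map of $\tilde K_t$ at $\pi\nu/\lambda$. In both cases $D^2\sigma=(\lambda A')^{-1}$ on the range of $P$, it vanishes on the orthogonal complement, and $\partial_t\sigma=-\lambda F(A')$. Completing a square gives
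$$
A\,D^2\sigma\,A\ge AP+PA-\lambda A' .
$$
Convexity and homogeneity give $\tr(\dot FA')\le F(A')$. Hence $\D(\sigma/F)\le-2\,\tr(\dot FBP)$. Both claims follow, because $\tr(\dot FB)=1$ and $B\le I$.
\end{proof}

For a convex body $K\subset\R^{n+1}$, let $\rho(K)$ be the least radius of a cylinder congruent to $\overline{B}^{\,k+1}_\rho\times\R^{n-k}$ that contains $K$. The following dichotomy is the central step.

\begin{proposition}\label{dich}
There are $\theta_0,C_1>0$ with the following property. Given $\theta\in(0,\theta_0)$ and $\eta>0$, there are $m_0$ and $\zeta>0$ such that every normalized pinched solution with $m\ge m_0$ and $\mu(-\theta)-\mu(-1)\le\zeta$ satisfies one of the following:
\begin{itemize}
\item[(a)] $\rho(K_t)\le(1+\eta)\sqrt{-2kt}$ for all $t\in[-1,0)$;
\item[(b)] $n>k$, and some shadow flow has $\tilde t_*\le C_1\sqrt\theta$.
\end{itemize}
\end{proposition}
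\begin{proof}
Fix $\theta<1/4$, and take a sequence of such solutions with $m_j\to\infty$ and $\mu(-\theta)-\mu(-1)\to0$. It suffices to prove that (a) or (b) holds along a subsequence. We omit the index $j$ and work on the time interval $[-1,-\theta]$.

The function $u=q-\mu(-1)$ is nonnegative, and there are points $P_j$ at time $-\theta$ with $u(P_j)\to0$. We may assume that the eigenvalues of $B(P_j)$ converge to $b_1\le\dots\le b_n$. Then $b_1\ge c_0$ and $b_{n-k+1}+\dots+b_n=1$. Until the last paragraph of the proof, constants may also depend on $\theta$ and on the $b_i$. Put
$$
\psi_0=\sum_{i=1}^n\Big(\tr B^i-\sum_lb_l^i\Big)^2 .
$$
This function vanishes exactly when $B$ has eigenvalues $b_1,\dots,b_n$. By \eqref{Dq},
\begin{equation}\label{psi0}
|\D\psi_0|\le C\Q,\qquad|\nabla\psi_0|_F^2\le C\psi_0\Q .
\end{equation}
For a small fixed $\epsilon>0$, the function $U=u+\epsilon\psi_0$ therefore satisfies
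$$
U\ge0,\qquad\D U\ge\tfrac14\Q,\qquad U(P_j)\to0 .
$$

\smallskip\noindent
\emph{Step 1: if $b_{n-k+1}<b_n$, then $FW\to2/b_n$ along any sequence of points with $U\to0$ and $t\ge-1/2$.}

The assumption forces $k\ge2$, so \eqref{cod} applies. Consider the vector valued function $Z=(X,t,F,\nu,\hat B)$. It is bounded by Lemma \ref{bounds}. The evolution equations, \eqref{cod} and \eqref{B2} give
\begin{equation}\label{DZ}
|\D Z|\le C(1+\Q).
\end{equation}
Along a subsequence the bodies converge uniformly in $t$, and the images of the maps $(Z,U)$ converge in the Hausdorff distance. Let $\Sigma$ be the compact set of those $z$ for which $(z,0)$ lies in the limit. If $z=(x,t,f,\nu,\hat B)\in\Sigma$, then $\nu$ is an outer normal of the limit body at $x$, and $\hat B$ has eigenvalues $0,b_1,\dots,b_n$. Let $\mathcal E(z)$ be its eigenspace for $b_n$. For $w\in\mathcal E(z)$ set
$$
v(z,w)=\big(w,\ 0,\ 0,\ fb_nw,\ -fb_n^2(w\otimes\nu+\nu\otimes w)\big).
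$$
We claim that if $z\in\Sigma$ has $t>-1$ and is a nearest point of $\Sigma$ to some $z_0$, then
\begin{equation}\label{perp}
\langle z-z_0,v(z,w)\rangle=0\qquad\text{for all }w\in\mathcal E(z).
\end{equation}
Let $z_1=(z+z_0)/2$ and $\phi=-\exp(-\lambda|\cdot-z_1|^2)$, with $\lambda>0$. The only minimum point of $\phi$ on $\Sigma$ is $z$. If $\Lambda_j\to\infty$ slowly enough, then $Z\to z$ at the minimum points of $\Lambda_jU+\phi(Z)$. At these points $t>-1$, so
$$
0\ge\tfrac14\Lambda_j\Q+\langle D\phi,\D Z\rangle-\sum_l\dot F^lD^2\phi(\nabla_lZ,\nabla_lZ).
$$
By \eqref{DZ}, \eqref{cod} and \eqref{B1}, the last two terms are bounded by $C(\lambda)(1+\Q)$. Hence $\Q\to0$ at these points. If $b_l=b_n$, then $l>n-k$ and $\dot F^l\ge2^{-N}$. For these $l$ it follows that $\nabla_lB\to0$ and $\nabla_lF\to0$. Thus, along a subsequence, $\nabla_lZ\to v(z,w_l)$, where the $w_l$ form an orthonormal basis of $\mathcal E(z)$. Passing to the limit and dividing by $|\phi(z)|$ gives
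$$
\lambda^2\sum_l\langle z-z_1,v(z,w_l)\rangle^2\le C\lambda ,
$$
with $C$ independent of $\lambda$. The sum does not depend on the basis, so $\lambda\to\infty$ proves \eqref{perp}.

Now take $z\in\Sigma$ with $t>-1$ and a unit vector $w\in\mathcal E(z)$. Let $R_\vartheta$ be the rotation by the angle $\vartheta$ from $\nu$ towards $w$, and put
$$
z(\vartheta)=\Big(x+\frac{R_\vartheta\nu-\nu}{fb_n},\ t,\ f,\ R_\vartheta\nu,\ R_\vartheta\hat BR_\vartheta^{-1}\Big),\qquad\text{so that}\qquad z'(\vartheta)=\frac{v(z(\vartheta),R_\vartheta w)}{fb_n}.
$$
Let $d(\vartheta)$ be the distance from $z(\vartheta)$ to $\Sigma$. The projection onto $\mathcal E$ is a fixed polynomial in $\hat B$. So, by \eqref{perp} at a nearest point, $|(d^2)'|\le Cd^2$ almost everywhere as long as $d$ is small. Hence $d\equiv0$. After half a turn we find that $x-2\nu/(fb_n)$ is a boundary point with normal $-\nu$. The width in the direction $\nu$ is therefore $2/(fb_n)$, which proves Step 1.

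\smallskip\noindent
\emph{Step 2: $b_{n-k+1}=b_n$.}

Suppose not, and let $Y=FW=F^2\cdot W/F$. By Lemma \ref{supp} and \eqref{Dq},
$$
\D Y\le2\alpha Y-4F^2+C(g+g^2).
$$
Recall that $\sum\dot F^l\beta_l=1$ and $\dot F^{n-k+1}\ge2^{-N}$. By Step 1 there is $c_1>0$ such that, along points with $U\to0$ and $t\ge-1/2$,
$$
2\alpha Y-4F^2=-4F^2\sum_l\dot F^l\beta_l\Big(1-\frac{\beta_l}{\beta_n}\Big)+o(1)\le-3c_1+o(1).
$$
Choose $\Lambda_j\to\infty$ with $\Lambda_jU(P_j)\to0$, and maximize $Y+c_1t-\Lambda_jU$ over $-1/2\le t\le-\theta$. At the maximum points $U\to0$, so $Y\to2/b_n$. Comparison with the value at $P_j$ shows that $t\to-\theta$. At these points, for large $j$, we thus have
$$
0\le\D(Y+c_1t-\Lambda_jU)\le-c_1+C(g+g^2)-\tfrac14\Lambda_j\Q .
$$
By \eqref{cod} the right-hand side is negative for large $j$, a contradiction.

\smallskip\noindent
\emph{Step 3: if $b_1=b_n$, then (a) holds for large $j$.}

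Here all $b_i$ equal $1/k$. On the set $\{0\le B\le I,\ F_0(B)=1\}$, the only maximum point of $q$ is $I/k$. Since $\mu(-1)\to q(I/k)$ and $\mu$ is nondecreasing, $B\to I/k$ uniformly on the whole interval $[-1,0)$.

Take any $t_j\in[-1,0)$. By Lemma \ref{bounds}, the support functions of $K_{t_j}/\sqrt{-t_j}$ subconverge, and the traceless parts of their Hessians on the sphere tend to zero. As $n\ge2$, the limit body is a ball. The rescaled bodies have lifespan $1$, so comparison with spheres shows that its radius is $\sqrt{2k}$. This gives (a).

\smallskip\noindent
\emph{Step 4: if $b_1<b_n$, then (b) holds for large $j$.}

By Step 2, $b_1<b_{n-k+1}$, and in particular $n>k$. After rotating each solution, we may assume that a fixed unit vector $e$ is a principal direction for $\kappa_1$ at $P_j$. Set
$$
y=(\hat B-b_1I)e,\qquad\psi=\psi_0+|y|^2+\delta_m .
$$
Then $\psi(P_j)\to0$. We claim that
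\begin{equation}\label{small}
\langle\nu,e\rangle^2+\sum_l\dot F^l\langle e_l,e\rangle^2\le C\psi .
\end{equation}
Indeed $\langle y,\nu\rangle=-b_1\langle\nu,e\rangle$ and $\langle y,e_l\rangle=(\beta_l-b_1)\langle e_l,e\rangle$. This controls all the terms except those with $|\beta_l-b_1|<(b_{n-k+1}-b_1)/2$. For these, either $\psi_0\ge c$, or else $\dot F^l\le C\delta_m$ by \eqref{F2}.

From \eqref{B1}, \eqref{B2} and \eqref{small} we get
$$
|\nabla y|_F^2\le C(\Q+\psi),\qquad|\D y|\le C\big(\Q+\sqrt\Q+(1+g)\sqrt\psi\,\big).
$$
Together with \eqref{psi0} this gives
$$
\D\psi\ge-C\Q-C(1+g)\psi,\qquad|\nabla\psi|_F^2\le C\psi(\Q+\psi).
$$
When $k=1$ we have no bound for $g$, but \eqref{Dq} gives $\D F^{-1/2}=F^{-1/2}(g^2/4-\alpha/2)$. Hence, for every $k$,
$$
\D(F^{-1/2}\psi)\ge F^{-1/2}\Big[\tfrac14g^2\psi-C\Q-C(1+g)\psi-Cg\sqrt{\psi(\Q+\psi)}\Big]\ge-C(\Q+\psi).
$$
Choosing first $\lambda$ large and then $\epsilon'$ small, we find that $V=u+\epsilon'e^{\lambda t}F^{-1/2}\psi$ satisfies
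$$
V\ge c\psi,\qquad\D V\ge c\psi,\qquad V(P_j)\to0 .
$$

Consider the shadow flow along $e$, and let $\Psi=(\tilde s(\pi\nu,t)-s(\nu,t))/F$. By Lemma \ref{supp} and \eqref{small}, $\D\Psi\le C\psi$ where $\nu\ne\pm e$. (The quotient in that lemma is always bounded, and $\psi\ge c$ if $\langle\nu,e\rangle^2\ge1/2$.) For every large constant $M$ we then have $\D(\Psi-MV)<0$ where $\nu\neq\pm e$. Since $\tilde s(\pi\nu,t)\ge c|\pi\nu|$, the function $\Psi-MV$ has no spatial maximum where $\nu=\pm e$. Its maximum is therefore attained at $t=-1$.

At that time $\Psi\le C|\langle\nu,e\rangle|\le C\sqrt V$, so the maximum is at most $C/M$. Letting $j\to\infty$ and then $M\to\infty$ gives $\limsup\Psi(P_j)\le0$. If $\xi\perp e$ denotes the normal at $P_j$, this means that
$$
\tilde s(\xi,-\theta)\le s(\xi,-\theta)+o(1).
$$

From now on constants depend only on $N$ and $c_0$. By \eqref{incl} and Lemma \ref{bounds}, there is a constant $\ell>1$ such that, if $\theta<\theta_0:=1/(4\ell)$ and $j$ is large,
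$$
\tilde s(\xi,-\ell\theta)-\tilde s(\xi,-\theta)\ge c\sqrt{\ell\theta}-C\sqrt\theta\ge\sqrt\theta .
$$
If $\tilde t_*>0$, then \eqref{speed} bounds the speed of the shadow flow on $[-1/2,0)$ by $C/\tilde t_*$. So the left-hand side is at most $C\ell\theta/\tilde t_*$, and (b) follows.
\end{proof}

For a smooth solution on $[t_0,t_*)$ we use the logarithmic time $\tau=\log\frac{t_*-t_0}{t_*-t}$. We call $\tau$ \emph{$\eta$-bad} if $\rho(K_t)>(1+\eta)\sqrt{2k(t_*-t)}$. For $n=1$, \emph{pinched} will mean that the ratio between the largest and the smallest initial curvature is at most the ratio $C/c$ in Lemma \ref{bounds}. With this convention shadow flows are pinched in every dimension.

\begin{proposition}\label{dens}
Let $k\le n\le N-1$ and $\eta\in(0,1)$. There are $L\ge2$ and $m_0$ such that, for every pinched solution with $m\ge m_0$, the $\eta$-bad times in $[0,L]$ have measure at most $\eta L$. If $n=k$, no $\tau\ge\eta L$ is $\eta$-bad.
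\end{proposition}
\begin{proof}
If $n=k=1$, we are dealing with curve shortening. The isoperimetric ratio of a convex curve decreases to that of the circle \cite{Ga,GH}. At a fixed logarithmic time it depends continuously on the initial curve in the Hausdorff distance, by comparison with homothetic curves. Up to similarities our initial curves lie in a compact set, so the convergence is uniform by Dini's theorem. The claim follows from Bonnesen's inequality.

Let $n\ge2$, and regard $\mu$ as a function of $\tau$. Given $\theta$, and $\zeta$ from Proposition \ref{dich}, call $\tau\ge2$ \emph{stationary} if $\mu(\tau+\log\frac1\theta)-\mu(\tau)\le\zeta$. The proposition applies at every stationary time, after normalizing it to $t=-1$. Since $\mu$ is monotone and bounded, the number of nonstationary times in any progression of step at least $2$ is bounded in terms of $N,\theta,\zeta$. If $n=k$, only (a) can occur, and the claim follows.

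Let $n>k$, and argue by induction. Take $L'$ corresponding to $n-1$ and $\eta/4$. Choose $\theta<\theta_0$ with $C_1\sqrt\theta\,e^{L'}\le\eta/4$. Consider a block $[\tau,\tau+L']$ with $\tau$ stationary, normalized to $-1\le t\le-e^{-L'}$. In case (a) it contains no bad time. In case (b), throughout the block,
$$
\rho(K_t)\le\rho(\tilde K_t),\qquad1\le\frac{\tilde t_*-t}{-t}\le1+\frac\eta4 .
$$
So an $\eta$-bad time for $K_t$ is $(\eta/4)$-bad for the shadow flow. The logarithmic time $\tilde\tau$ of the shadow flow stays in $[0,L']$, and $d\tau\le2\,d\tilde\tau$. Thus the bad times in the block have measure at most $\eta L'/2$. It remains to take for $L$ a large multiple of $L'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $N=2$ the result is contained in \cite{GH}, so let $N\ge3$. The solutions $K_t^m$ of Section \ref{sec2} satisfy $\kappa_1\ge1/(2R)$. By \eqref{speed}, their speeds at the time $T_*/2$ are bounded for large $m$. From that time on they are therefore pinched, with $c_0$ independent of $m$. Since $T^m\to T$ uniformly, Lemma \ref{bounds} gives (1), and shows that $K^m_t\to\overline{\Omega_t}$ for each $t$ close to $T_*$.

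Apply Proposition \ref{dens} on consecutive intervals of length $L$, and let $m\to\infty$ using Fatou's lemma. We find that the set of $\tau$ for which $\rho(\Omega_t)>(1+\eta)r(t)$ has upper density at most $\eta$. This set grows as $\eta$ decreases, so it has density zero.

Let $k=N-2$. By Helly's theorem, the functions $\mu$ of the solutions $K^m_t$ subconverge to a bounded monotone function. Hence every sufficiently large $\tau$ is stationary for all large $m$ in the subsequence. The shadow flows have dimension $k$, so the last assertion of Proposition \ref{dens} applies to them. By the block argument above, $\tau+L'$ is not bad. Thus $\rho(\Omega_t)\le(1+\eta)r(t)$ for all $t$ close to $T_*$.

It remains to show that $\rho(\Omega_t)\le(1+\eta')r(t)$ implies \eqref{round} when $\eta'$ is small. We use two facts, which hold for the smooth solutions and pass to the limit.

First, by \eqref{F1}, a cylinder of radius $\rho$ moves with speed at least $k/\rho$. If it contains $\Omega_t$, comparison shows that its axis passes within $\sqrt{\rho^2-r(t)^2}$ of the extinction point. This gives the second inclusion in \eqref{round}, with $E$ orthogonal to the axis.

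Second, let $D_t$ be the section of the body by a $(k+1)$-dimensional plane through the extinction point. Since $F$ dominates the trace of $A$ on every $k$-plane, Meusnier's formula shows that $\partial D_t$ moves at least as fast as its mean curvature. Let $\varrho$ be the radius of the ball with the same volume as $D_t$. Minkowski's inequality for the total mean curvature gives $(\varrho^2)'\le-2k$, hence $\varrho\ge r(t)$. So the convex set $\Omega_t\cap E$ has at least the volume of $E\cap B_{r(t)}$, and it lies in a slightly larger concentric ball. This gives the first inclusion.
\end{proof}

\section{The asymptotic profile for $k=N-1$}\label{sec4}

Throughout this section $k=N-1$ and $\Omega$ is smooth. Then $F=H$, and \eqref{S} reads $\D S=t|\nabla\log H|^2$. Away from the origin $T$ is smooth and $|DT|=1/H$. In a frame adapted to $\Gamma_t$, with normal $DT/|DT|$, the tangential, mixed and normal parts of $D^2T$ are
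$$
-\frac AH,\qquad-\frac{\nabla H}{H^2},\qquad-\frac{\Delta H+|A|^2H}{H^3};
$$
see \cite{CM}. The normalized flow converges to a sphere exponentially fast with all derivatives \cite{H,GH}. Writing $\ell=T_*-T$, we therefore have, for some $\gamma\in(0,\frac12)$,
\begin{equation}\label{hess}
c\,\ell\le|DT|^2\le C\ell,\qquad\|D^2T+I/k\|\le C\ell^\gamma .
\end{equation}
In particular $T\in C^2(\overline\Omega)$ and $|\nabla\log H|^2\le C\ell^{2\gamma-1}$.

For a symmetric matrix $M$ and a unit vector $\omega$,
$$
\Pmk(M)=\tr(M|_{\omega^\perp})-\mathcal R,\qquad\mathcal R=\lambda_N(M)-\langle M\omega,\omega\rangle\ge0 .
$$
Let $b$ be the component of $M\omega$ in $\omega^\perp$, and suppose that the gap $d=\langle M\omega,\omega\rangle-\lambda_{\max}(M|_{\omega^\perp})$ is positive. The eigenvalue equation reads $\mathcal R=\langle(\lambda_N(M)-M|_{\omega^\perp})^{-1}b,b\rangle$. Hence
\begin{equation}\label{gap}
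\mathcal R\le|b|^2/d,\qquad\mathcal R=|b|^2/d+O(d^{-2}),
\end{equation}
the latter as $d\to\infty$ with $b$ and $M|_{\omega^\perp}$ bounded. Set $S_p=(T-T_p)/\eps$.

\begin{lemma}\label{barrier}
For small $\eps$ and every $t_1\in[0,T_*)$,
$$
\min_{\Gamma_{t_1}}S_p\le S_p\le\max_{\Gamma_{t_1}}S_p+C(T_*-t_1)^\gamma\qquad\text{in }\Omega_{t_1}.
$$
\end{lemma}
\begin{proof}
By \eqref{visc}, \eqref{alg} and $D^2T(0)=-I/k$, the function $T_p-\lambda T$ has no interior local maximum when $\lambda>1$. Letting $\lambda\to1$ gives the first inequality.

For the second, let $\varphi=\Phi(T)$, where $\Phi'(t)=1-\chi(t)$ and $\chi(t)=K\eps(T_*-t+\eps)^{\gamma-1}$. For fixed $K$ we have $\chi=o(1)$ and $\Phi''=o(1/\eps)$. By \eqref{bdry}, the matrix in \eqref{visc} is $\Phi'M$, with
$$
M=D^2T+\sigma\,DT\otimes DT,\qquad\sigma\ge c/\eps .
$$
Take $\omega=DT/|DT|$, or any unit vector at the origin. By \eqref{hess} we always have $\mathcal R\le C\ell^\gamma$. If $\ell\ge\eps$, then $d\ge c\ell/\eps$, and \eqref{gap} gives $\mathcal R\le C\eps\ell^{2\gamma-1}$. So $\mathcal R\le\chi(T)$ everywhere if $K$ is large and $\eps$ is small. Consequently
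$$
\Pmk(\Phi'M)=-(1-\chi)(1+\mathcal R)>-1 .
$$
Hence $T_p-\varphi$ has no interior local minimum. Since $\int_{t_1}^{T_*}\chi\le C\eps(T_*-t_1)^\gamma$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The supremum of the source term in \eqref{S} is integrable in time, so $S$ is bounded. Also $\min_{\Gamma_t}S$ is nondecreasing; call its limit $S(0)$. By parabolic estimates, the rescalings of $S$ at the singularity subconverge to a solution of the heat equation on shrinking spheres whose minimum equals $S(0)$ at all times. By the strong maximum principle this solution is constant. So $S$ is continuous at the origin.

Lemma \ref{barrier} with $t_1=0$ gives $0\le S_p\le C$. Fix $t_1<t_2<T_*$. Let $\psi$ be smooth on $\{0\le T\le t_2\}$, and put $\varphi=T-\eps\psi$. Then
$$
\omega:=\frac{D\varphi}{|D\varphi|}=\frac{DT}{|DT|}-\eps H\nabla\psi+O(\eps^2),\qquad\tr(D^2\psi|_{DT^\perp})=\Delta_{\Gamma_t}\psi-\partial_t\psi .
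$$
With the formula for the mixed part of $D^2T$, these give $\tr(D^2\varphi|_{\omega^\perp})=-1+\eps\D\psi+O(\eps^2)$. By \eqref{gap} and $T_p=T+O(\eps)$, the left-hand side of \eqref{visc} is therefore
\begin{equation}\label{exp}
\eps\big(\D\psi-T|\nabla\log H|^2\big)+O(\eps^2).
\end{equation}

Take $\psi=S\pm\Theta(T)$, where $\Theta$ is smooth, $\Theta(0)=0$, $\Theta'>0$ and $\Theta(t_2)\ge C+\sup S$. Then \eqref{exp} equals $\pm\eps\Theta'+O(\eps^2)$. By \eqref{visc}, for small $\eps$ neither of the functions $\pm(S_p-S)-\Theta(T)$ has a local maximum in $\{0<T<t_2\}$. Both are nonpositive on the boundary of this set, so $|S_p-S|\le\Theta(T)$ there. As $\Theta(t_1)$ can be arbitrarily small, $S_p\to S$ uniformly on $\{T\le t_1\}$. Lemma \ref{barrier} and the continuity of $S$ extend the convergence to all of $\overline\Omega$. Thus
$$
T_p=T-\eps S+o(\eps)\qquad\text{uniformly in }\overline\Omega .
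$$

Since $U_p=(\eps T_p)^{1/\eps}$, the expansions of $U_p$ and $M_p$ follow. Moreover $M_p^\eps=\eps\max T_p$, so \eqref{hess} gives
$$
\frac{T_p(M_p^{\eps/2}y)}{\max T_p}=1-\eps\frac{|y|^2}{2k}+o(\eps)
$$
locally uniformly. This is the Gaussian limit.

Finally, if $N=2$, then $\int_{\Gamma_t}H\,ds=2\pi$, which gives $T_*=|\Omega|/2\pi$. Equation \eqref{S} yields
$$
\frac d{dt}\int_{\Gamma_t}HS\,ds=t\int_{\Gamma_t}\frac{|\nabla H|^2}{H}\,ds .
$$
Integrating in time gives the value of $\Lambda$.
\end{proof}

\section{Some examples}\label{sec5}

Let $k\le N-2$ and $h\in\mathcal H_a$. Set
$$
v(x)=1-\frac{|x'|^2}{2k}-h(x''),\qquad\Omega=\{v>0\}.
$$
Then $B_{\sqrt{2k}}\subset\Omega\subset B_{\sqrt{2/a}}$. Since $D^2v\le-aI$, at each boundary point $\Omega$ lies in a tangent ball of radius $\max_{\partial\Omega}|Dv|/a$. So $\Omega\in\CR$ for this radius.

For $\lambda\ge0$ the matrix $D^2v+\lambda\,Dv\otimes Dv$ is at least $-I/k$. It equals $-I/k$ on the vectors of $\R^{k+1}\times\{0\}$ orthogonal to $Dv$, which form a space of dimension at least $k$. Hence
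$$
\Pmk(D^2v+\lambda\,Dv\otimes Dv)=-1 .
$$
It follows that $(\eps v)^{1/\eps}$ solves \eqref{DP}. This is immediate for smooth $h$, and follows by mollification in general. By uniqueness, $T_p=T=v$ for every $p\in(0,1)$. In particular the ellipsoids whose $k+1$ shortest axes are equal shrink homothetically. Moreover
\begin{equation}\label{explicit}
\tilde U_p(y)=\Big[1-\eps\Big(\frac{|y'|^2}{2k}+\frac{h(\sqrt\eps\,y'')}\eps\Big)\Big]^{1/\eps}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm4}]
The class $\mathcal H_a$ is compact for locally uniform convergence, and invariant under $h\mapsto r^{-2}h(r\,\cdot)$. By \eqref{explicit}, it suffices to find $h\in\mathcal H_a$ whose rescalings accumulate, as $r\to0$, at every element of $\mathcal H_a$.

Let $h_0(z)=a'|z|^2/2$ with $a<a'<1/k$. Choose a sequence $h_j$ in $\mathcal H_a$ such that every tail is dense and the eigenvalues of each $D^2h_j$ lie in a compact subset of $(a,1/k)$. Convex combinations with $h_0$ provide such a sequence.

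Take cutoff functions $0\le\chi_j\le1$, compactly supported away from $0$ and equal to $1$ for $1/j\le|z|\le j$. If $\chi_j$ varies slowly in $\log|z|$, then $|z||D\chi_j|+|z|^2|D^2\chi_j|$ is as small as we wish. The Hessian of $h_0+\chi_j(h_j-h_0)$ is then close to a convex combination of $D^2h_0$ and $D^2h_j$, so this function belongs to $\mathcal H_a$.

Finally let $r_j\to0$ so fast that the supports of $\chi_j(\cdot/r_j)$ are disjoint and tend to $0$. Put
$$
h(z)=h_0(z)+\sum_jr_j^2\,\big[\chi_j(h_j-h_0)\big](z/r_j).
$$
Then $h\in\mathcal H_a$, and $r_j^{-2}h(r_j\,\cdot)-h_j\to0$ locally uniformly.
\end{proof}

\end{document}
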